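\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\MF}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\jacobi}[2]{{\genfrac{(}{)}{}{}{#1}{#2}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Supersingular primes in families]{Supersingular primes for almost all elliptic curves in a family}
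\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an arbitrary non-isotrivial family of elliptic curves over
number fields, depending on integer parameters. The fields may be
totally imaginary and may vary with the parameters. If the Galois
representation of the generic curve has an element of trace zero, we
prove that almost every member of the family has infinitely many
supersingular primes of degree one. If it has no such element, then no
member does. In particular, almost every elliptic curve over any given
number field has infinitely many supersingular primes.
\end{abstract}

\maketitle

\section{Introduction}

Every elliptic curve over a number field is expected to have infinitely
many supersingular primes. Deuring~\cite{deuring} settled the case of
complex multiplication. Elkies treated all curves over fields with a
real place~\cite{e1,e2}, and also curves satisfying a parity condition
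on the norm of $j-1728$ \cite[p.~566]{e1}. Jao~\cite{jao} added most
rational points of $X_0(p)/w_p$ for six odd primes $p$, and
Nguyen~\cite{nguyen} recently dealt with $p=2$. Analogues on Shimura
curves, such as those of Chen~\cite{chen}, again use a real place. In
this article we prove the conjecture for almost all curves over every
number field. More generally, we prove it for almost all members of any
family in which supersingular primes of degree one are not ruled out by
a congruence.

Let $F$ be a field of characteristic zero and let
$j\in F\setminus\{0,1728\}$. An elliptic curve over $F$ with invariant
$j$ gives a representation
$\rho\colon\Gal(\overline F/F)\to\GL_2(\widehat\Z)$, which is determined
by $j$ up to a quadratic twist. We call $(F,j)$ \emph{obstructed} if no
element of the image has trace $0$. By compactness, this means that for
some $N$ no element has trace $0$ modulo $N$. At a supersingular prime
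of prime norm $p\ge5$ the trace of Frobenius is $0$. Hence an obstructed
curve over a number field has only finitely many supersingular primes of
degree one. The heuristic of Lang and Trotter~\cite{lt} predicts the
converse.

By a \emph{family} we mean a polynomial $f\in\Z[t_1,\dots,t_n,X]$ that
is irreducible over $\Q$, has degree $d\ge1$ in $X$, and involves at
least one $t_i$. Let $F$ be the fraction field of $\Q[t,X]/(f)$, and let
$j\in F$ be the class of $X$; it is transcendental over $\Q$. We call
$a\in\Z^n$ \emph{admissible} if $f(a,X)$ is irreducible over $\Q$ of
degree $d$ and does not vanish at $0$ or $1728$. For such $a$, let $j_a$
be a root of $f(a,X)$, and let $E_a$ be an elliptic curve over
$K_a=\Q(j_a)$ with invariant $j_a$. Put $|a|=\max|a_i|$. All but
$O(T^{n-1/2}\log T)$ of the points with $|a|\le T$ are admissible
\cite[Chapter~13]{serre-mw}. Our main result is as follows.

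\begin{theorem}\label{main}
Let $f$ be a family.
\begin{enumerate}
\item If $(F,j)$ is obstructed, then every $E_a$ has only finitely many
supersingular primes of degree one.
\item Suppose $(F,j)$ is not obstructed, and let $A>0$. Then for all but
$O_{f,A}(T^n/(\log T)^A)$ of the points $a\in\Z^n$ with $|a|\le T$, the
curve $E_a$ has infinitely many supersingular primes of degree one.
\end{enumerate}
\end{theorem}

For the family of all Weierstrass equations we obtain a power saving.

\begin{corollary}\label{weier}
Let $K$ be any number field, fix a $\Z$-basis of $\OO_K$, and put
$n=2[K:\Q]$. Among the pairs $(a_4,a_6)\in\OO_K^2$ with coordinates at
most $T$ in absolute value, all but
$O_\varepsilon(T^{n-1/4+\varepsilon})$ define an elliptic curve
$y^2=x^3+a_4x+a_6$ with infinitely many supersingular primes.
\end{corollary}

Section~\ref{classpoly} adapts Elkies's argument so that one
supersingular prime takes over the role of the real place. We then have
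to supply that first prime. The family need not come from a modular
curve, so it is not clear that it has any supersingular fibres over prime
fields. Section~\ref{covers} produces such fibres from suitable CM
points. Section~\ref{proof} completes the proof with a sieve, and
Section~\ref{examples} gives examples. We do not prove the conjecture
for every curve; Section~\ref{further} describes what remains open.

\section{Roots of class polynomials}
\label{classpoly}

Let $\ell\equiv7\bmod8$ be prime, let $D$ be $-\ell$ or $-4\ell$, and let
$P_D\in\Z[X]$ be the class polynomial of discriminant $D$. We recall
some facts from~\cite{cox}. Both polynomials are irreducible of the same
odd degree, and both split in the Hilbert class field $H$ of
$k=\Q(\sqrt{-\ell})$. The roots can be indexed by the class group so
that $\Gal(H/k)$ acts by translations and the other elements of
$\Gal(H/\Q)$ act by reflections $x\mapsto c-x$. Since the class number is
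odd, each reflection fixes exactly one root.

Let $v$ be $\infty$, $\ell$, or a prime inert in $k$. The place of $k$
above $v$ is complex or principal, so it splits completely in $H$. The
decomposition group at $v$ is therefore generated by a reflection. Hence
$P_D$ has exactly one root $r_v$ in $\Q_v$, and its other roots form
conjugate pairs in $\Q_v(\sqrt{-\ell})$. The real root is
$j((1+\sqrt{-\ell})/2)$ for $D=-\ell$ and $j(\sqrt{-\ell})$ for
$D=-4\ell$. These tend to $-\infty$ and $+\infty$ respectively as
$\ell\to\infty$.

\begin{lemma}\label{law}
Let $g\in\Z[X]$ have no root in common with $P_D$, and suppose that
$\ell\nmid g(1728)$. Then
$$
\prod_{q\text{ inert in }k}(-1)^{\ord_q g(r_q)}
=\sgn g(r_\infty)\cdot\jacobi{g(1728)}{\ell}.
$$
\end{lemma}

\begin{proof}
Let $R\in\Z\setminus\{0\}$ be the product of the values of $g$ at the
roots of $P_D$. The Hilbert symbol $(R,-\ell)_v$ is $1$ when $v$ splits
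in $k$, and this includes $v=2$. At any other place, $R/g(r_v)$ is a
norm from $\Q_v(\sqrt{-\ell})$, so $(R,-\ell)_v=(g(r_v),-\ell)_v$.

Elkies~\cite{e1} showed that $P_D$ is congruent modulo $\ell$ to $X-1728$
times a square. The quadratic factors of $P_D$ over $\Q_\ell$ define a
ramified extension, so they reduce to squares. Thus
$r_\ell\equiv1728\bmod\ell$. The stated identity is now the product
formula for $(R,-\ell)_v$.
\end{proof}

The next lemma lets us choose the position of the $p$-adic root. It is a
$p$-adic counterpart of the way the bounded real root is placed
in~\cite[\S3]{jao}.

\begin{lemma}\label{place}
Let $p\ge5$, let $s\in\F_p\setminus\{0,1728\}$ be supersingular, and let
$\xi\in\Z_p$ lift $s$. Let $m$ be a positive multiple of $8$ prime to
$p$. There are infinitely many primes $\ell\equiv-1\bmod m$ such that
$p$ is inert in $\Q(\sqrt{-\ell})$ and $\ord_p(r_p-\xi)=1$ for at least
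one of $D=-\ell$, $D=-4\ell$.
\end{lemma}

\begin{proof}
Take $E/\F_p$ with invariant $s$. Let $\OO$ be its geometric endomorphism
ring and $\pi$ its Frobenius, so that $\pi^2=-p$. Put
$$
\Lambda=\{u\in\OO: u\pi=-\pi u\}.
$$
Then $\Lambda\otimes\Q$ has dimension one over $\Q(\pi)$, and
$u^2=-\deg u$ for $u\in\Lambda$. A subscript $q$ on $\OO$ or $\Lambda$
denotes completion.

For $q\ne p$ we have $\OO_q=\End(T_qE)$. The order $\Q_q[\pi]\cap\OO_q$
is generated by a matrix that is not scalar modulo $q$, so $T_qE$ is
free of rank one over it. Conjugation on this order therefore gives an
element $u_q\in\Lambda_q$ of determinant $-1$. If $q$ is also odd, then
$\Z_q[\pi]$ is maximal, and so $\Lambda_q=\Z_q[\pi]u_q$.

The element $\pi$ is a uniformizer of the maximal order $\OO_p$, so
$\Lambda_p$ contains a unit $\delta$. It also contains the unit
$\delta'=\delta(1+\pi)$, and
\begin{equation}\label{commutator}
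\delta\delta'-\delta'\delta=2\delta^2\pi\notin p\OO_p .
\end{equation}

Choose $u_0\in\Lambda$ congruent to $u_q$ modulo $m\Lambda_q$ for each
$q\mid m$, and to $\delta$ modulo $p\Lambda_p$. Let $\fa$ be the
fractional ideal of $\Q(\pi)$ prime to $mp$ with $\Lambda_q=\fa_qu_0$ for
all $q\nmid mp$. The description of $\Lambda_q$ gives
$\mathrm N\fa\cdot\deg u_0=1$. Every ray class contains infinitely many
primes of degree one. So there are infinitely many such primes $\fl$
with $\fl\fa=(\alpha)$ and $\alpha\equiv1\bmod 2mp$. For each of them,
$u=\alpha u_0$ lies in $\Lambda$ and is congruent to $u_0$ modulo
$mp\Lambda$, and $\deg u=\mathrm N\fl$. We obtain an infinite set
$U\subset\Lambda$ of elements congruent to $\delta$ modulo $p$ whose
degrees are primes $\ell\equiv-1\bmod m$. Let $U'$ be the set obtained
from $\delta'$ in the same way.

Let $u\in U\cup U'$ have degree $\ell$. The field
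$\Q(u)\cong\Q(\sqrt{-\ell})$ embeds in $\OO\otimes\Q$ and is unramified
at $p$, so $p$ is inert in it. By Serre--Tate theory and~\cite{gross},
there is a unique lift $E_u$ of $E$ to $W=W(\overline\F_p)$ to which $u$
lifts. Moreover, the elements of $\OO$ that lift to $E_u\bmod p^2$ are
those lying in $\Z_p[u]+p\OO_p$ \cite[Proposition~3.3]{gross}. The ring
$\End(E_u)$ contains $u$, so its discriminant $D$ is $-\ell$ or $-4\ell$.
The Frobenius automorphism of $W$ carries $E_u$ to the lift attached to
$\pi u\pi^{-1}=-u$, which is $E_u$ again. Hence $j(E_u)\in\Z_p$, and so
$j(E_u)$ is the root $r_p$ of $P_D$. It is congruent to $\xi$ modulo $p$.

Suppose that $j(E_u)\equiv j(E_{u'})\equiv\xi\bmod p^2$ for some $u\in U$
and $u'\in U'$. Since $s\ne0,1728$, the two curves are isomorphic over
$W/p^2$, by an isomorphism reducing to $\pm1$. Then
$u'\in\Z_p[u]+p\OO_p$, so $u$ and $u'$ commute modulo $p\OO_p$. This
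contradicts~\eqref{commutator}. Therefore $\ord_p(j(E_u)-\xi)=1$ for all
$u$ in at least one of the sets $U$, $U'$.
\end{proof}

\begin{proposition}\label{seed}
Let $g\in\Z[X]$, and let $p\ge5$ be a prime not dividing $g(1728)$.
Suppose that $g\bmod p$ has a simple root $s\in\F_p^\times$ which is
supersingular. Then $g$ has a supersingular root in $\F_q$ for infinitely
many primes $q$.
\end{proposition}

\begin{proof}
Suppose that there are only finitely many such primes. Let $m$ be $8$
times the product of those other than $p$ and of the prime factors of
$g(1728)$. Let $\ell\equiv-1\bmod m$ be a prime, large enough for
Lemma~\ref{law} to apply.

Every prime dividing $m$ splits in $\Q(\sqrt{-\ell})$ and is a square
modulo $\ell$. So the right side of the identity in Lemma~\ref{law} is
$\sgn g(r_\infty)\sgn g(1728)$. For large $\ell$, this sign depends only
on whether $D$ is $-\ell$ or $-4\ell$. If $q\ne p$ is inert, then
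$q\nmid m$ and $r_q\bmod q$ is supersingular, so $\ord_qg(r_q)=0$. Thus
only $p$ can contribute to the left side.

Taking $\ell\equiv-1\bmod mp$ makes $p$ split. This shows that the right
side is $+1$ for both types of $D$. Now let $\xi\in\Z_p$ be the root of
$g$ lifting $s$. Since $s\ne1728$, Lemma~\ref{place} provides arbitrarily
large $\ell$ and a choice of $D$ for which $p$ is inert and
$\ord_pg(r_p)=\ord_p(r_p-\xi)=1$. For these the left side is $-1$, a
contradiction.
\end{proof}

\section{CM points on covers of the $j$-line}
\label{covers}

Suppose that a point of a curve over the $j$-line has CM by $k$, and that
its residue field does not contain $k$. Then half of the degree one
primes of that field lie above primes inert in $k$, and they give
supersingular points over prime fields. This section shows that such CM
points exist on every unobstructed cover.

\begin{theorem}\label{cm}
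Let $F_0$ be a finite extension of the rational function field $\Q(j)$,
and let $C$ be the normalization of the affine $j$-line in $F_0$. Suppose
that $(F_0,j)$ is not obstructed. Then for infinitely many imaginary
quadratic fields $k$ there is a closed point $c\in C$ such that $j(c)$
has CM by an order in $k$ and $\Q(c)$ does not contain $k$.
\end{theorem}

Fix an algebraic closure of $\Q(j)$ containing $\Qb$. Let $\MF_N$ be the
field cut out by the action on the $N$-torsion of the generic elliptic
curve, taken up to sign. This is the modular function field of level
$N$. Its constant field is $\Q(\zeta_N)$, and its Galois group over
$\Q(j)$ is $\GL_2(\Z/N)/\{\pm1\}$ \cite[Chapter~6]{shimura}. Put
$\MF=\bigcup_N\MF_N$.

Let $L_0$ be the Galois closure of $F_0/\Q(j)$. Choose $N\ge3$ with
$L_0\cap\MF\subset\MF_N$ and $L_0\Qb\cap\MF\Qb\subset\MF_N\Qb$, and put
$L=L_0\MF_N$. Then
\begin{equation}\label{level}
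L\cap\MF=\MF_N,\qquad L\Qb\cap\MF\Qb=\MF_N\Qb .
\end{equation}
In this section $K$ denotes the constant field $L\cap\Qb$. It is Galois
over $\Q$, and $K\cap\Q^{\ab}=\Q(\zeta_N)$ by~\eqref{level}. If $k$ is a
quadratic field not contained in $K$, then $\Gal(Kk/k)=\Gal(K/\Q)$, and
hence
\begin{equation}\label{constants}
Kk\cap k^{\ab}=k(\zeta_N),\qquad K\cap k^{\ab}=\Q(\zeta_N).
\end{equation}

The field $K\MF_N$ is the function field of the curve $Y=Y(N)_K$, which
classifies triples $(E,P_1,P_2)$ with $P_1,P_2$ a basis of $E[N]$ of Weil
pairing $\zeta_N$. Let $Z\to Y$ be the normalization of $Y$ in $L$. It is
a geometrically connected Galois cover over $K$, possibly ramified, with
group $G=\Gal(L/K\MF_N)$. By~\eqref{level}, no nontrivial intermediate
cover of $Z_\C\to Y_\C$ is dominated by a modular curve $Y(M)$.

\subsection{Independence of Hecke translates}

For a prime $\ell\equiv1\bmod N$, let $Y_\ell$ classify a point of $Y$
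together with a subgroup $H\subset E$ of order $\ell$. There are two
finite \'etale maps $\pi_1,\pi_2\colon Y_\ell\to Y$. The first forgets
$H$, and the second passes to $E/H$ with the images of $P_1,P_2$. On the
upper half plane they are induced by $\tau\mapsto\tau$ and
$\tau\mapsto\ell\tau$.

The last step in the following proof is Serre's argument for Hecke
operators on noncongruence subgroups~\cite{thompson}; see
also~\cite{berger}.

\begin{lemma}\label{indep}
Work over $\C$, and let $Z'\to Y$ be a finite cover by a smooth connected
curve. For all sufficiently large primes $\ell\equiv1\bmod N$, the curve
$$
Z'\times_{Y,\pi_1}Y_\ell\times_{\pi_2,Y}Z
$$
is irreducible.
\end{lemma}

\begin{proof}
We may assume that $Z'/Y$ is Galois. The maps $\pi_1,\pi_2$ have degree
$\ell+1$ and no proper intermediate covers. So for large $\ell$ the
pullbacks $\pi_1^*Z'$ and $\pi_2^*Z$ are connected, with the same Galois
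groups as $Z'$ and $Z$. If their fibre product over $Y_\ell$ is
reducible, they have a nontrivial common Galois subcover. This means that
$\pi_1^*W'\cong\pi_2^*W$ for Galois subcovers $W'$ of $Z'$ and $W$ of
$Z$, with a common group $Q\ne1$.

Suppose that $W'$ is branched over $b\in Y$. Then $\pi_2$ maps all
$\ell+1$ points of $\pi_1^{-1}(b)$ into the branch locus of $Z$. A
positive definite integral quadratic form in at most two variables
represents a prime at most $12$ times, so there are at most $12$
isogenies of degree $\ell$ between two given elliptic curves. This bounds
$\ell$ in terms of $Z$. For large $\ell$, therefore, $W'$ is unramified
over $Y$, and then so is $W$.

The covers $W',W$ now correspond to surjections
$\phi',\phi\colon\Gamma(N)\to Q$. With
$\alpha=\operatorname{diag}(\ell,1)$, we may normalize them so that
$\phi'(\gamma)=\phi(\alpha\gamma\alpha^{-1})$ for
$\gamma\in\Gamma(N)\cap\Gamma_0(\ell)$. Let $\Delta$ be the principal
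congruence subgroup of level $N$ in $\SL_2(\Z[1/\ell])$. Being dense in
$\SL_2(\Q_\ell)$, it is the amalgam of $\Gamma(N)$ and
$\alpha^{-1}\Gamma(N)\alpha$ over $\Gamma(N)\cap\Gamma_0(\ell)$
\cite[II.1.4]{trees}. So the two maps extend to a homomorphism
$\Delta\to Q$.

By Mennicke's theorem~\cite{mennicke}, every subgroup of finite index in
$\SL_2(\Z[1/\ell])$ contains a principal congruence subgroup, of some
level $M$ prime to $\ell$. We apply this to the kernel of $\Delta\to Q$.
The congruence subgroup is normalized by $\alpha$, so $\phi$ is trivial
on $\Gamma(M)$. Thus $Y(M)$ dominates $W$, a contradiction.
\end{proof}

\subsection{Irreducible fibres above CM points}

A standard way to prove that a fibre is irreducible is to realize each
conjugacy class as a Frobenius class, using a different prime for each
class; compare~\cite{zannier}. For a CM point we can prescribe the
reduction at only one prime. We make up for this with the fact that some
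Hecke translates of a CM point are also its Galois conjugates, which
Edixhoven~\cite{edixhoven} used for the Andr\'e--Oort conjecture.

\begin{proposition}\label{irred}
Let $\beta\in M_2(\Z/N)$ have trace zero, and let $\KK$ be a finite set
of imaginary quadratic fields containing those that lie in $K$. There is
a point $z=(E,P_1,P_2)\in Y(\Qb)$ with the following properties:
\begin{enumerate}
\item $E$ has CM by an order in a field $k\notin\KK$;
\item some endomorphism of $E$ has matrix $\beta$ in the basis $P_1,P_2$;
\item $Z\to Y$ is unramified over $z$, and $\Gal(\Qb/Kk(z))$ acts
transitively on the fibre.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\gamma_1,\dots,\gamma_r$ represent the conjugacy classes of $G$, and
put $\widetilde G=\Gamma(N)/\Gamma(N^2)\times G^r$. Apply
Lemma~\ref{indep} $r$ times, starting from $Z'=Y(N^2)$. This gives
distinct primes $\ell_1,\dots,\ell_r\equiv1\bmod N$ with
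$\ell_i-1>2r|\widetilde G|$ and the following property. Let $Y'$ be the
fibre product of the curves $Y_{\ell_i}$ over $Y$, formed with the maps
$\pi_1$. Pull back $Y(N^2)$ along the projection $Y'\to Y$, and pull back
$Z$ along each of the $r$ maps $Y'\to Y$ given by $\pi_2$. Then the fibre
product $\widetilde Y$ of these $r+1$ covers of $Y'$ is geometrically
irreducible. It is Galois over $Y'$ with group $\widetilde G$, over the
field $K(\zeta_{N^2})$.

Remove from $Y'$ the points sent to the branch locus of $Z$ by any of
these $r+1$ maps. Choose a large prime $p$ that is inert in every field
of $\KK$, and a prime $\fp$ of $K(\zeta_{N^2})$ above it. Since $p$ is
large, the covers extend to finite \'etale covers at $\fp$ with
geometrically irreducible reductions.

Let $\F_q$ be a large extension of the residue field of $\fp$. A point of
$Y'(\F_q)$ is a tuple $(\overline E,P_1,P_2,H_1,\dots,H_r)$; let $\pi$
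denote the Frobenius endomorphism of $\overline E$. By the Chebotarev
theorem over finite fields, at least $(|\widetilde G|^{-1}+o(1))q$ of
these points satisfy:
\begin{enumerate}
\item[(a)] $\pi$ acts on $\overline E[N^2]$ by $1+N\beta$;
\item[(b)] for each $i$, the point of $Y(\F_q)$ given by
$\overline E/H_i$ has Frobenius class $\gamma_i$ in $Z\to Y$.
\end{enumerate}

Let $\lambda_i$ be the eigenvalue of $\pi$ on $H_i$. Choosing a generator
of $H_i$ defines a geometrically connected modular cover of $Y'$ with
group $(\Z/\ell_i)^\times$. So at most $(2/(\ell_i-1)+o(1))q$ points have
$\lambda_i^2\equiv q\bmod\ell_i$. The number of supersingular points is
bounded as $q$ grows. By our choice of the $\ell_i$, we can therefore fix
an ordinary point satisfying (a) and (b), with
$\lambda_i^2\not\equiv q\bmod\ell_i$ for every $i$.

Put $\OO=\End(\overline E)$ and $k=\Q(\pi)$. The prime $p$ splits in $k$,
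so $k\notin\KK$. By (a), the element $(\pi-1)/N$ lies in $\OO$ and acts
on $\overline E[N]$ by $\beta$. Modulo $\ell_i$, the characteristic
polynomial of $\pi$ has the distinct roots $\lambda_i$ and $q/\lambda_i$.
Hence $\ell_i$ splits in $k$ and is prime to the conductor of $\OO$, and
$H_i$ is the kernel of the ideal $\fl_i=(\ell_i,\pi-\lambda_i)$.

Let $E$ be the canonical lift of $\overline E$ to $W=W(\F_q)$, so that
$\End(E)=\OO$. Lifting $P_1,P_2$ gives a point $z\in Y(W)$. Let
$z_i\in Y(W)$ be its quotient by $E[\fl_i]$. These points are algebraic.
We view them in $Y(\Qb)$ through an embedding of $\Qb$ into an algebraic
closure of $W[1/p]$ that extends the given embedding of
$K(\zeta_{N^2})$. The point $z$ satisfies (1) and (2), and it is not a
branch point.

By the main theorem of complex multiplication
\cite[Theorem~5.4]{shimura}, $z$ is defined over $k^{\ab}$, and the Artin
symbol of an id\`ele supported at $\fl_i$ carries $z$ to $z_i$. This
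automorphism fixes $\zeta_N$, since $\ell_i\equiv1\bmod N$.
By~\eqref{constants} it extends to an automorphism of $\Qb$ fixing $Kk$.

The fibre of $Z$ over $z$ is a $G$-torsor. The action of
$\Gal(\Qb/Kk(z))$ on it defines a subgroup $G_z\subset G$ up to
conjugacy. Since $z$ and $z_i$ are conjugate over $Kk$, the groups $G_z$
and $G_{z_i}$ are conjugate. On the other hand,
$Kk(z_i)\subset W[1/p]$, so (b) shows that $G_{z_i}$ contains a conjugate
of $\gamma_i$. Thus $G_z$ meets every conjugacy class of $G$. No proper
subgroup of a finite group does so, and hence $G_z=G$.
\end{proof}

\subsection{Proof of Theorem~\ref{cm}}

By hypothesis there is $\sigma\in\Gal(L/F_0)$ whose restriction to
$\MF_N$ is represented by a matrix $S\in\GL_2(\Z/N)$ of trace zero. We
choose $\beta=\left(\begin{smallmatrix}x&y\\w&-x\end{smallmatrix}\right)$
in $M_2(\Z/N)$ with $\tr(S\beta)=0$, such that $\beta$ is not scalar
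modulo any prime $p\mid N$. This is possible because the kernel of a
linear form on $\Z_p^3$ is a direct summand of rank at least two, and so
contains a vector $(x,y,w)$ with $(y,w)\not\equiv(0,0)\bmod p$. As both
matrices have trace zero,
\begin{equation}\label{anti}
S\beta+\beta S=\tr(S\beta)I=0 .
\end{equation}

Let $\KK$ be any finite set of imaginary quadratic fields that contains
$\Q(i)$, $\Q(\sqrt{-3})$, those lying in $K$, and the CM fields of any
branch values of $L/\Q(j)$ that are singular moduli. Take $z$, $E$ and
$k$ from Proposition~\ref{irred}. Put $\OO=\End(E)$ and $j_0=j(E)$, and
choose a point $\tilde z$ of $Z$ above $z$. Since $L/\Q(j)$ is unramified
at $j_0$, there is a homomorphism
$$
\theta\colon\Gal(\Qb/\Q(j_0))\to\Gal(L/\Q(j)),\qquad
\tau(h(\tilde z))=(\theta(\tau)h)(\tilde z)
$$
for all regular functions $h$ on $Z$. The restriction of $\theta(\tau)$
to $\MF_N$ is, up to sign, the action of $\tau$ on $E[N]$ for a model of
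$E$ over $\Q(j_0)$. We shall find $\tau$ that acts nontrivially on $k$
and satisfies $\theta(\tau)=\sigma$.

Since $\beta$ is not scalar modulo any prime factor of $N$, the ring
$\OO/N\OO$ acts on $E[N]$ as $(\Z/N)[\beta]$, and this ring is the full
centralizer of $\beta$. By the theory of complex multiplication,
$\Gal(\Qb/k(j_0))$ maps onto $(\OO/N\OO)^\times/\{\pm1\}$. The field
$\Q(j_0)$ has a real place and so does not contain $k$. An automorphism
over $\Q(j_0)$ that is nontrivial on $k$ carries each endomorphism to its
dual, so its matrix conjugates $\beta$ to $-\beta$. By~\eqref{anti}, $S$
does the same. The two matrices therefore differ by a unit of $\OO/N\OO$.
Hence there is $\tau_0$, nontrivial on $k$, such that $\theta(\tau_0)$
and $\sigma$ agree on $\MF_N$.

Let $k'\subset k^{\ab}$ be generated over $k$ by the values at $z$ of the
functions in $\MF_N$ that are regular there. Then $\theta$ maps
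$\Gal(\Qb/k')$ into the middle term of
$$
1\to G\to\Gal(L/\MF_N)\to\Gal(K/\Q(\zeta_N))\to1 .
$$
The image contains $G$ by Proposition~\ref{irred}(3), and it maps onto
the quotient by~\eqref{constants}. So
$\theta(\tau_1)=\theta(\tau_0)^{-1}\sigma$ for some $\tau_1$ fixing $k'$,
and $\tau=\tau_0\tau_1$ has the required properties.

Let $c\in C$ be the image of $\tilde z$. Since $\sigma$ fixes $F_0$, the
automorphism $\tau$ fixes $\Q(c)$. It does not fix $k$, so
$k\not\subset\Q(c)$. As $\KK$ may be taken arbitrarily large, infinitely
many fields $k$ occur. \qed

\section{Proof of the main theorem}
\label{proof}

Let $V$ be the open subset of the hypersurface $f=0$ on which
$$
X\cdot f(t,1728)\cdot\frac{\partial f}{\partial X}\ne0 .
$$
It is a smooth integral variety over $\Q$ of dimension $n$, with function
field $F$. Both $j$ and $j-1728$ are units on $V$, so there is an
elliptic curve over $V$ with invariant $j$.

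\subsection{The obstructed case}

The representation $\rho$ of this curve factors through the surjection
$\Gal(\overline F/F)\to\pi_1(V)$. An admissible $a$ gives a point
$(a,j_a)\in V(K_a)$, and the Galois image of the fibre at this point is
conjugate to a subgroup of the image of $\rho$. So if $(F,j)$ is
obstructed, then so is $(K_a,j_a)$. This proves Theorem~\ref{main}(1).

\subsection{The unobstructed case}
\label{sieve}

Let $F_0$ be the algebraic closure of $\Q(j)$ in $F$, and let $C$ be as
in Theorem~\ref{cm}. The pair $(F_0,j)$ is not obstructed, since $(F,j)$
is not. As $V$ is normal, the map $j$ factors through a morphism
$V\to C$, whose generic fibre is geometrically integral. We can therefore
choose a dense open subset $C'\subset C$, and models over some $\Z[1/M]$,
such that every fibre over $C'$ is geometrically integral of dimension
$n-1$. By the Lang--Weil estimate, for large $p$ each point of
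$C'(\F_p)$ has at least $p^{n-1}/2$ preimages in $V(\F_p)$.

Let $s(p)$ be the number of points of $C'(\F_p)$ with supersingular
$j$-invariant. Let $\Omega_p\subset\F_p^n$ be the projection of the set
of points $(t,X)\in V(\F_p)$ with $X$ supersingular. The projection is at
most $d$ to one, so for $p$ greater than some $p_0\ge5$ we have
$$
|\Omega_p|\,p^{-n}\ge\frac{s(p)}{2dp}.
$$

Suppose that $a$ is admissible and that $a\bmod p\in\Omega_p$ for some
$p>p_0$. By the definition of $V$, Proposition~\ref{seed} applies to
$g=f(a,X)$. So $g$ has a supersingular root in $\F_q$ for infinitely many
$q$. With finitely many exceptions, these roots correspond to degree one
primes of $K_a$ at which $E_a$ has good supersingular reduction.

Let $\mathcal E(T)$ be the number of admissible $a$ with $|a|\le T$ for
which $E_a$ has only finitely many supersingular primes of degree one.
These $a$ avoid $\Omega_p$ for every $p>p_0$. The large sieve
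\cite[Chapter~12]{serre-mw} gives
\begin{equation}\label{large}
\mathcal E(T)\ll\frac{T^n}{\mathcal L(\sqrt T)},\qquad
\mathcal L(y)=\sum_{b\le y}\ \prod_{p\mid b}\frac{s(p)}{2dp},
\end{equation}
where $b$ runs over squarefree integers with no prime factor up to $p_0$.

Fix $m\ge1$. By Theorem~\ref{cm} there are closed points $c_1,\dots,c_m$
of $C'$ with distinct CM fields $k_i\not\subset\Q(c_i)$. Let $\nu(p)$ be
the number of pairs $(i,\fp)$ such that $p$ is inert in $k_i$ and $\fp$
is a degree one prime of $\Q(c_i)$ above $p$. For large $p$ these pairs
give distinct points of $C'(\F_p)$, and the points are supersingular by
Deuring's criterion. After enlarging $p_0$, we thus have
$s(p)\ge\nu(p)$.

Apart from finitely many, the primes $\fp$ counted for a given $i$ are
exactly the degree one primes of $\Q(c_i)$ that are inert in the
quadratic extension $k_i\Q(c_i)$. Mertens's theorem for these two fields
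gives
$$
\sum_{p\le y}\frac{\nu(p)\log p}{p}=\frac m2\log y+O(1).
$$
The function $\nu$ is bounded, so the usual estimate for sums of
multiplicative functions \cite[Theorem~1.1]{ik} gives
$\mathcal L(y)\gg(\log y)^{m/4d}$. Taking $m\ge4dA$ in~\eqref{large}
proves Theorem~\ref{main}(2). \qed

\subsection{Proof of Corollary~\ref{weier}}

Write $a_4$ and $a_6$ as linear forms in their coordinates
$t_1,\dots,t_n$, and put $j=6912a_4^3/(4a_4^3+27a_6^2)\in K(t)$. The
conjugates of $a_4$ and $a_6$ are $n$ independent linear forms. So $j$
has $[K:\Q]$ distinct conjugates over $\Q(t)$, and its minimal polynomial
defines a family with $F=K(t)$. For admissible $a$ with nonzero
discriminant we have $K_a\cong K$, and $E_a$ is a twist of the given
Weierstrass curve.

Since $K(a_4,a_6)=K(j,a_6/a_4)$, the field $F$ is purely transcendental
over $K(j)$. Hence $F_0=K(j)$, and the image of $\rho$ contains
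$\SL_2(\widehat\Z)$ up to sign. In particular the family is not
obstructed.

The curve $C'$ is the $j$-line over $K$ with finitely many points
removed. The number of supersingular invariants in $\F_p$ is at least
half the class number of $\Q(\sqrt{-p})$~\cite{deuring}. By Siegel's
theorem, $s(p)\gg p^{1/2-\varepsilon}$ for all large $p$ that split
completely in $K$. Keeping only these primes in~\eqref{large} gives
$\mathcal L(\sqrt T)\gg T^{1/4-\varepsilon}$. \qed

\section{Examples}
\label{examples}

\subsection{Relationship to earlier work}

Fouvry and Murty~\cite{fm} proved the Lang--Trotter asymptotic for
supersingular primes on average over all Weierstrass equations over $\Q$,
and James and Smith~\cite{js} obtained average results over Galois number
fields. Such results count primes up to a bound tied to the size of the
coefficients, so they do not give infinitely many primes for any one
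curve. For general one-parameter families there are upper
bounds~\cite{ss}. Katz~\cite{katz} discusses the existence of fibres with
a prescribed trace in the function field setting. Jones and
Vissuet~\cite{jv} classify the curves over $\Q(t)$ for which some trace
is excluded by a congruence.

Both cases of Theorem~\ref{main} occur. Consider the curves
$y^2=x^3+ax^2+x$ over $\Q(i)$, with $a=t_1+t_2i$. The point
$(1,\sqrt{a+2})$ has order $4$ and is rational up to sign, and the
cyclotomic character is trivial modulo $4$. So every trace is
$2\bmod4$, and the family is obstructed. The member with $a=i-2$ is the
curve that Elkies singled out as lying beyond his method.

Next let $p$ be a prime for which $X_0(p)/w_p$ has genus zero, as
in~\cite{jao}, and write $t_1/t_2$ for a Hauptmodul. The minimal
polynomial of $j$ over $\Q(t_1,t_2)$ is a family with $d=2$. Its generic
Galois image contains $\pm\operatorname{diag}(1,-1)$ for some choice of
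sign. So almost all rational points of $X_0(p)/w_p$ have infinitely many
supersingular primes that split in the quadratic field $\Q(j)$. The
argument of~\cite{jao} does not specify how its primes decompose in this
field.

\subsection{A curve over $\Q(i)$}

The hypothesis of Proposition~\ref{seed} is easy to check for a given
curve. The semistable curve $y^2+xy=x^3+i$ has $j=1/(432-i)$, which is a
root of
$$
g(X)=186625X^2-864X+1\equiv10(X-5)(X-6)\pmod{13}.
$$
The invariant $5$ is supersingular modulo $13$, and
$1728\equiv12\bmod13$. Hence this curve has infinitely many supersingular
primes lying above rational primes congruent to $1\bmod4$.

\section{Further directions}
\label{further}

Two cases of the conjecture remain beyond our method. The first is an
individual unobstructed curve over a totally imaginary field.
Proposition~\ref{seed} needs one suitable supersingular prime to start
from, and the sieve supplies it only for almost all curves. The second is
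a general member of an obstructed family. All but finitely many of its
supersingular primes have degree two, and such primes make no
contribution to the left side of Lemma~\ref{law}.

One would also like a power saving in Theorem~\ref{main}(2) for every
family. By~\eqref{large} it would suffice to prove
$\sum_{p\le y}s(p)\gg y^{1+\delta}$ for some $\delta>0$.
Theorem~\ref{cm} shows only that the average of $s(p)$ over $p\le y$
tends to infinity.

\end{document}
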